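\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Ritt}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Commuting branched coverings of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be commuting branched coverings of the $2$-sphere, of degree at least two. We show that either $f$ and $g$ are self-coverings of the same Euclidean orbifold, or they have iterates which differ by a homeomorphism commuting with both. This extends the theorem of Fatou, Julia and Ritt from rational maps to all branched coverings. The homeomorphism cannot be removed, even when $f$ is an expanding Thurston map. We also describe the centralizer of a non-Euclidean branched covering, and we prove the same dichotomy for Thurston maps which commute up to isotopy.
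\end{abstract}

\maketitle

\section{Introduction}

The problem of deciding when two rational maps commute goes back to Fatou, Julia and Ritt (\cite{Fatou,Julia,Ritt}). In this paper we treat the same problem for \emph{branched coverings} of the sphere $S^2$. All branched coverings and homeomorphisms will preserve orientation, and $f^n$ denotes the $n$th iterate of $f$.

For a branched covering $f$ of degree at least $2$ and a point $x\in S^2$, let $\nu_f(x)\in\{1,2,\dots,\infty\}$ be the least common multiple of the local degrees $\deg_{f^n}(y)$, taken over all $n\geq1$ and $y\in f^{-n}(x)$. The postcritical set of $f$ is $P_f=\{x \mid \nu_f(x)>1\}$, and $f$ is a \emph{Thurston map} if $P_f$ is finite. We call $f$ \emph{Euclidean} if
\[
\sum_{x\in S^2}\Bigl(1-\frac1{\nu_f(x)}\Bigr)=2.
\]
The Euclidean maps are the Thurston maps with parabolic orbifold. They are self-coverings of the orbifold $(S^2,\nu_f)$, and the rational ones are, up to conjugacy, the power maps, the Chebyshev polynomials and their negatives, and the Latt\`es maps (see \cite{DH,BM}). Our main result is the following dichotomy.

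\begin{theorem}\label{t:main}
Let $f$ and $g$ be branched coverings of $S^2$ of degree at least $2$ such that $f\circ g=g\circ f$. Then at least one of the following holds.
\begin{enumerate}
\item The maps $f$ and $g$ are Euclidean, and $\nu_f=\nu_g$.
\item There exist $m,n\geq1$ and a homeomorphism $\mu$, commuting with $f$ and $g$, such that $f^m=\mu\circ g^n$.
\end{enumerate}
\end{theorem}

\noindent We assume no smoothness, expansion or postcritical finiteness. In particular, commuting branched coverings with multiplicatively independent degrees are always Thurston maps with at most four postcritical points. Example~\ref{ex:flap} shows that $\mu$ cannot be omitted.

Outside the Euclidean case, we can describe all the maps which commute with $f$. Let $\Aut(f)$ be the group of homeomorphisms commuting with $f$.

\begin{theorem}\label{t:centralizer}
Let $f$ be a non-Euclidean branched covering of $S^2$ of degree at least $2$. There are finitely many branched coverings $g_1,\dots,g_q$ such that the branched coverings commuting with $f$ are exactly the maps
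\[
f^k\circ g_s\circ\mu,\qquad k\geq0,\quad 1\leq s\leq q,\quad \mu\in\Aut(f).
\]
\end{theorem}

Thurston maps are usually studied up to isotopy, and the dichotomy persists there, whether or not the maps are obstructed.

\begin{theorem}\label{t:isotopy}
Let $f$ and $g$ be Thurston maps, and let $P$ be a finite set which contains their critical values and is mapped into itself by both. Suppose that $f\circ g$ and $g\circ f$ are isotopic rel $P$. Then $P_f=P_g$, and at least one of the following holds.
\begin{enumerate}
\item The maps $f$ and $g$ are Euclidean, and $\nu_f=\nu_g$.
\item There exist $m,n\geq1$ and a homeomorphism $\mu$ of $(S^2,P_f)$ such that, up to isotopy rel $P_f$, the map $\mu$ commutes with $f$ and $g$ and $f^m=\mu\circ g^n$.
\end{enumerate}
\end{theorem}

For rational maps, Theorem~\ref{t:main} is the following classical result. Fatou and Julia obtained it under additional hypotheses, and Eremenko \cite{Eremenko} later completed their approach.

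\begin{Ritt}[Ritt \cite{Ritt}]
Two commuting rational maps of degree at least $2$ are both Euclidean or have a common iterate.
\end{Ritt}

\noindent Indeed, if $f$ and $g$ are rational then $\mu$ is a M\"obius transformation commuting with $f$, and so has finite order. The counterpart of Theorem~\ref{t:centralizer} for rational maps is due to Pakovich \cite{PakFinite}. The method of Fatou, Julia and Eremenko linearizes the maps at a repelling periodic point, and \cite{PakFinite} counts M\"obius conjugacy classes. Neither tool is available for branched coverings. Ritt's method, which studies the monodromy of the inverse functions, is closer to ours.

A related equation has already been studied in the topological setting. Bonk and Meyer \cite{BM,BMtorus} asked whether every quotient of a torus endomorphism is Euclidean, and Llavayol and Xavier \cite{LX} proved that it is. Pakovich \cite{PakBranched} recently extended his theory of semiconjugate rational maps to branched coverings. To our knowledge, the commutation equation had remained open in this setting, even for expanding Thurston maps.

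All three theorems come from a result about a single map. A \emph{factorization} of $f^n$ is a pair $(u,v)$ of branched coverings of $S^2$, possibly of degree one, with $f^n=u\circ v$. We call $u$ a \emph{left factor} of $f^n$.

\begin{theorem}\label{t:factor}
Let $f$ be a non-Euclidean branched covering of $S^2$ of degree at least $2$. There exists $k\geq 0$ such that every factorization $(u,v)$ of an iterate of $f$ has the form
\[
u=f^i\circ u_0,\qquad v=v_0\circ f^j,
\]
where $i,j\geq0$ and $(u_0,v_0)$ is a factorization of $f^l$ for some $l\leq k$.
\end{theorem}

Results of this kind were proved by Zieve and M\"uller \cite{ZM} for polynomials, and by Pakovich \cite{PakTame} for tame rational maps.

Our strategy is to recover $f$ from the ramification of any large left factor of its iterates. Choose a random backward orbit of a point $x$, and let $\xi^x$ be the reciprocal of the total local degree along it. By the Riemann--Hurwitz formula, a left factor of degree $D$ determines these random variables up to a total error of $2/D$. So if two large left factors are independent, then each $\xi^x$ is nearly independent of itself, and hence nearly constant. The variables $\xi^x$ are constant precisely when $f$ is Euclidean. This is a probabilistic form of a principle used by Ritt \cite{Ritt} and Pakovich \cite{PakSemi}: connected fiber products of genus zero have very restricted ramification.

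Sections~\ref{s:variance} and~\ref{s:smallest} concern towers of rational function fields and involve no dynamics. We apply them in Section~\ref{s:factor} to prove Theorem~\ref{t:factor}. Theorems~\ref{t:main} and~\ref{t:centralizer} are deduced in Section~\ref{s:commuting}. Section~\ref{s:isotopy} contains the proof of Theorem~\ref{t:isotopy} and the example.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The ramification variance of a tower}\label{s:variance}

\begin{definition}
Let $M$ be a rational function field in one variable over $\C$. A \emph{tower} $K/M$ is an infinite extension which is the union of an increasing sequence of finite extensions of $M$, each a rational function field. A \emph{subextension} is a field between $M$ and $K$, and a \emph{level} is a subextension of finite degree over $M$.
\end{definition}

By L\"uroth's theorem, each level $N$ is the function field of a Riemann sphere $X_N$, and $K/N$ is again a tower. We identify the points of $X_N$ with the places of $N$. If $y\in X_N$ lies over $x\in X_M$, we write $e(y|x)$ for the local degree of $X_N\to X_M$ at $y$.

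Fix an algebraic closure $\overline K$, and put $G_A=\Gal(\overline K/A)$ for each subextension $A$. We regard $G_M$, with its Haar measure, as a probability space. For each $x\in X_M$ choose a place $\overline x$ of $\overline K$ over $x$. Given a level $N$ and $\sigma\in G_M$, let $x_N(\sigma)\in X_N$ be the restriction of $\sigma\overline x$ to $N$, and define
\[
\xi^x_N(\sigma)=\frac1{e(x_N(\sigma)|x)},\qquad \xi^x=\inf_N\xi^x_N,\qquad \omega(x)=\E\,\xi^x .
\]
The value $\xi^x_N(\sigma)$ depends only on the coset $G_N\sigma$, and it does not increase when $N$ grows. Thus $\xi^x$ is the limit of $\xi^x_N$ along any increasing sequence of levels with union $K$. It takes its values in the compact set
\[
\Lambda=\{1,\tfrac12,\tfrac13,\dots\}\cup\{0\}.
\]
For $y\in X_N$, the symbols $\xi^y$ and $\omega(y)$ refer to the tower $K/N$. We begin with the basic properties of these variables.

\begin{proposition}\label{p:basic}
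Let $N$ be a level of a tower $K/M$, and let $y\in X_N$ lie over $x\in X_M$.
\begin{enumerate}
\item\label{i:law} The event $x_N=y$ has probability $e(y|x)/[N:M]$.
\item\label{i:cond} Conditioned on this event, $\xi^x$ has the law of $\xi^y/e(y|x)$.
\item\label{i:RH} We have
\[
\sum_{x\in X_M}\bigl(1-\omega(x)\bigr)=2\qquad\text{and}\qquad \sum_{x\in X_M}\E\bigl(\xi^x_N-\xi^x\bigr)=\frac2{[N:M]}.
\]
\item\label{i:limit} If $N_1\subseteq N_2\subseteq\cdots$ are levels of unbounded degree, then $\xi^x_{N_j}\to\xi^x$ almost surely, even if their union is not $K$.
\item\label{i:indep} If a level $L$ is linearly disjoint from $N$ over $M$, then $\xi^x_L$ and $\xi^x_N$ are independent.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $F/M$ be a finite Galois extension containing $N$, with ramification index $e$ over $x$. The restriction of $\sigma\overline x$ to $F$ is uniformly distributed on the $[F:M]/e$ places over $x$. Exactly $[F:N]\,e(y|x)/e$ of them lie over $y$, which gives \eqref{i:law}.

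Let $L\supseteq N$ be a level and let $z\in X_L$ lie over $y$. By \eqref{i:law}, the probability that $x_L=z$, given that $x_N=y$, is $e(z|y)/[L:N]$. Hence the conditional law of $\xi^x_L$ is the law of $\xi^y_L/e(y|x)$. Letting $L$ increase to $K$ gives \eqref{i:cond}.

By \eqref{i:law}, the number of points of $X_N$ over $x$ is $[N:M]\,\E\,\xi^x_N$. Since $X_N$ and $X_M$ are spheres, the Riemann--Hurwitz formula reads
\[
\sum_{x\in X_M}\bigl(1-\E\,\xi^x_N\bigr)=2-\frac2{[N:M]}.
\]
Monotone convergence gives the first identity in \eqref{i:RH}, and subtraction gives the second. The second identity shows that the monotone sequence in \eqref{i:limit} converges to $\xi^x$ in mean, and so almost surely.

Finally, if $[LN:M]=[L:M][N:M]$, then the injection $G_{LN}\backslash G_M\to (G_L\backslash G_M)\times(G_N\backslash G_M)$ is a bijection. So the cosets $G_L\sigma$ and $G_N\sigma$ are independent, which gives \eqref{i:indep}.
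\end{proof}

\begin{definition}
The \emph{variance} of a level $N$ is $V(N)=\sum_{y\in X_N}\Var\xi^y$.
\end{definition}

Parts \eqref{i:law} and \eqref{i:cond} of Proposition~\ref{p:basic} have the following consequence.

\begin{corollary}\label{c:up}
If $N\subseteq N'$ are levels and $V(N)=0$, then $V(N')=0$.
\end{corollary}

The next lemma says that independence forces the variance to be small.

\begin{lemma}\label{l:disjoint}
Suppose that a level $N$ of $K/M$ is linearly disjoint over $M$ from an infinite subextension $A$. Then $V(M)\leq 2/[N:M]$.
\end{lemma}

\begin{proof}
By Proposition~\ref{p:basic}\eqref{i:limit}, $\xi^x$ is almost surely a limit of variables $\xi^x_L$ with $L\subseteq A$. By part \eqref{i:indep}, it is therefore independent of $\xi^x_N$. Since $0\leq\xi^x\leq\xi^x_N\leq1$, we get
\[
\Var\xi^x\leq\E(\xi^x\xi^x_N)-\omega(x)^2=\omega(x)\,\E(\xi^x_N-\xi^x)\leq\E(\xi^x_N-\xi^x).
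\]
Now sum over $x$ and use part \eqref{i:RH}.
\end{proof}

We next show that a level of small variance is close to a Euclidean orbifold. The solutions of $\sum(1-1/\nu_i)=2$ with $\nu_i\in\{2,3,\dots,\infty\}$ are
\[
(\infty,\infty),\quad(2,2,\infty),\quad(3,3,3),\quad(2,4,4),\quad(2,3,6),\quad(2,2,2,2).
\]
So if numbers $\lambda_i\in\Lambda$ satisfy $\sum(1-\lambda_i)=2$, then they all belong to
\[
\Lambda_0=\{1,\tfrac12,\tfrac13,\tfrac14,\tfrac16,0\}.
\]

\begin{lemma}\label{l:near}
For every $\varepsilon>0$ there exists $\delta>0$ with the following property. If $N$ is a level with $V(N)<\delta$, then there is a function $\lambda\colon X_N\to\Lambda_0$ such that $\sum_x(1-\lambda(x))=2$ and $|\omega(x)-\lambda(x)|<\varepsilon$ for all $x\in X_N$.
\end{lemma}

\begin{proof}
Write $V=V(N)$. By Proposition~\ref{p:basic}\eqref{i:RH}, at most eight points satisfy $\omega(x)\leq3/4$. Choose distinct points $x_1,\dots,x_8$ which include all of them.

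Let $x$ be any other point, and let $t$ be the probability that $\xi^x\neq1$. On this event $\xi^x\leq1/2$, so $t/2\leq1-\omega(x)\leq t$. In particular $t<1/2$. If $\xi'$ is an independent copy of $\xi^x$, then
\[
\Var\xi^x=\tfrac12\,\E\bigl[(\xi^x-\xi')^2\bigr]\geq\tfrac14\,t(1-t)\geq\tfrac18\bigl(1-\omega(x)\bigr).
\]
Hence the sum of $1-\omega(x)$ over all such $x$ is at most $8V$.

Since $\xi^{x_i}$ takes its values in $\Lambda$, there exists $\lambda_i'\in\Lambda$ with $|\omega(x_i)-\lambda'_i|\leq\sqrt V$. It follows that
\[
\Bigl|\sum_{i=1}^8(1-\lambda'_i)-2\Bigr|\leq8V+8\sqrt V.
\]
The set $\Lambda^8$ is compact. So if $V$ is small enough in terms of $\varepsilon$, there exists $(\lambda_i)\in\Lambda^8$ with $\sum(1-\lambda_i)=2$ and $|\lambda_i-\lambda_i'|<\varepsilon/2$ for all $i$. Put $\lambda(x_i)=\lambda_i$, and put $\lambda=1$ elsewhere. This function has the required properties once $\sqrt V<\varepsilon/2$ and $8V<\varepsilon$.
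\end{proof}

\begin{proposition}\label{p:gap}
Let $M_0\subseteq M_1\subseteq\cdots$ be levels of unbounded degree, and suppose there is an integer $d$ with $[M_{j+1}:M_j]\leq d$ for all $j$. If $V(M_j)\to0$, then $V(M_j)=0$ for all large $j$.
\end{proposition}

\begin{proof}
Put $\varepsilon=1/(36d)$. For all large $j$ we have $dV(M_j)<\varepsilon^2$, and Lemma~\ref{l:near} provides a function $\lambda_j$ on $X_{M_j}$. We consider only such $j$.

Let $y\in X_{M_{j+1}}$ lie over $x\in X_{M_j}$, and put $e=e(y|x)\leq d$. The event $x_{M_{j+1}}=y$ has probability at least $1/d$, and the conditional mean of $\xi^x$ on it is $\omega(y)/e$. By Jensen's inequality,
\[
\bigl(\omega(y)/e-\omega(x)\bigr)^2\leq d\Var\xi^x<\varepsilon^2 .
\]
Hence $|\lambda_{j+1}(y)/e-\lambda_j(x)|<3\varepsilon=1/(12d)$. Both $\lambda_{j+1}(y)/e$ and $\lambda_j(x)$ are integer multiples of $1/(12e)$, so they are equal.

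By induction, if $k\geq j$ and $z\in X_{M_k}$ lies over $x$, then $e(z|x)\lambda_j(x)=\lambda_k(z)\leq1$. Thus $\xi^x_{M_k}\geq\lambda_j(x)$, and Proposition~\ref{p:basic}\eqref{i:limit} gives $\xi^x\geq\lambda_j(x)$ almost surely. On the other hand,
\[
\sum_x\bigl(1-\E\,\xi^x\bigr)=2=\sum_x\bigl(1-\lambda_j(x)\bigr).
\]
So $\xi^x=\lambda_j(x)$ almost surely for every $x$, and $V(M_j)=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A tower of positive variance has a smallest infinite subextension}\label{s:smallest}

By Proposition~\ref{p:basic}\eqref{i:limit}, every infinite subextension determines the variables $\xi^x$. We now consider the group of symmetries of these variables, and show that its fixed field lies in every infinite subextension.

\begin{proposition}\label{p:smallest}
Let $K/M$ be a tower in which every level has positive variance. Then there is an infinite subextension $R$ with the following properties.
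\begin{enumerate}
\item\label{i:smallest} Every infinite subextension contains $R$.
\item\label{i:uniform} For each level $L\subseteq R$ there exists $C$ such that every level $N$ with $[N:M]>C$ contains $L$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\tau\in G_M$ put
\[
\Delta(\tau)=\sum_{x\in X_M}\int_{G_M}\bigl|\xi^x(\tau\sigma)-\xi^x(\sigma)\bigr|\,d\sigma.
\]
Invariance of Haar measure gives $\Delta(\tau^{-1})=\Delta(\tau)$ and $\Delta(\tau\tau')\leq\Delta(\tau)+\Delta(\tau')$. If $N$ is a level and $\tau\in G_N$, then $\xi^x_N(\tau\sigma)=\xi^x_N(\sigma)$. So Proposition~\ref{p:basic}\eqref{i:RH} and the triangle inequality give
\begin{equation}\label{e:delta}
\Delta(\tau)\leq\frac4{[N:M]}\qquad\text{for all }\tau\in G_N.
\end{equation}
The subgroups $G_N$ are open, and their indices are unbounded. It follows that $\Delta$ is finite and continuous, and that its zero set $H$ is a closed subgroup. Let $R$ be the fixed field of $H$.

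If $A$ is an infinite subextension, then \eqref{e:delta}, applied to the levels contained in $A$, shows that $G_A\subseteq H$. Hence $R\subseteq A$. This proves \eqref{i:smallest}, and shows in particular that $R\subseteq K$.

If $L\subseteq R$ is a level, then $G_M\setminus G_L$ is compact and disjoint from $H$. So $\Delta\geq c$ on this set for some $c>0$. If $[N:M]>4/c$, then \eqref{e:delta} gives $G_N\subseteq G_L$, that is, $L\subseteq N$. This proves \eqref{i:uniform}.

It remains to show that $R/M$ is infinite. Suppose instead that $R$ is a level, so that $H=G_R$ has finite index. Fix $x\in X_M$. By Fubini's theorem, $\xi^x$ is almost surely constant on each coset $H\sigma$. Suppose that $x_R(\sigma)=x_R(\sigma')$. The group $G_R$ acts transitively on the places of $\overline K$ over this point, so $\sigma'=\tau\sigma\rho$ with $\tau\in H$ and $\rho\,\overline x=\overline x$. Right multiplication by $\rho$ preserves both Haar measure and $\xi^x$, and it takes $H\sigma$ to $H\sigma'$. The constants on these two cosets therefore agree.

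Thus $\xi^x$ is almost surely constant on each event $x_R=y$. Proposition~\ref{p:basic}\eqref{i:cond} now gives $V(R)=0$, contrary to the hypothesis.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Factorizations of the iterates of a branched covering}\label{s:factor}

From now on we often write composition as juxtaposition. Branched coverings are surjective, so they can be cancelled on the right.

\subsection{The tower of a branched covering}

Fix a complex structure $J$ on $S^2$ compatible with the orientation. For each branched covering $u$ there is a unique complex structure $u^*J$ for which $u\colon(S^2,u^*J)\to(S^2,J)$ is holomorphic.

Let $f$ be a branched covering of degree $d\geq2$. The surfaces $X_n=(S^2,(f^n)^*J)$ are Riemann spheres, and $f\colon X_{n+1}\to X_n$ is holomorphic. Their function fields form a chain $K_0\subset K_1\subset\cdots$. If $K$ is its union, we call $K/K_0$ the \emph{tower of $f$}.

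The complex structures on the $X_n$ vary with $n$, but the local degrees do not. By Proposition~\ref{p:basic}\eqref{i:law}, the law of $\xi^x$ for the tower $K/K_n$ depends only on the point $x\in S^2$, and not on $n$. In particular $V(K_n)=V(K_0)$ for all $n$. We denote this number by $V(f)$.

\begin{lemma}\label{l:euclid}
We always have $\sum_x(1-1/\nu_f(x))\geq2$. The map $f$ is Euclidean if and only if $V(f)=0$.
\end{lemma}

\begin{proof}
By definition $\xi^x\geq1/\nu_f(x)$, so
\[
2=\sum_x\bigl(1-\omega(x)\bigr)\leq\sum_x\bigl(1-1/\nu_f(x)\bigr).
\]
If equality holds, then $\xi^x=1/\nu_f(x)$ almost surely for every $x$, and $V(f)=0$.

Conversely, suppose $V(f)=0$, and write $1/\nu(x)$ for the almost sure value of $\xi^x$. Proposition~\ref{p:basic}\eqref{i:cond}, with $N=K_1$, gives $\nu(f(y))=\deg_f(y)\,\nu(y)$ for all $y$. So if $\nu(x)$ is finite, it is divisible by every local degree of an iterate of $f$ over $x$. Hence $\nu_f\leq\nu$, and $\sum(1-1/\nu_f)\leq\sum(1-1/\nu)=2$.
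\end{proof}

We now translate factorizations into levels. A factorization $(u,v)$ of $f^n$ gives holomorphic maps
\[
X_n\xrightarrow{\ v\ }(S^2,u^*J)\xrightarrow{\ u\ }X_0,
\]
and hence a level $N(u,v)\subseteq K_n$ of degree $\deg u$ over $K_0$. By L\"uroth's theorem, every level contained in $K_n$ arises in this way. Note that $N(u,vf)=N(u,v)$ and $N(f^i,f^{n-i})=K_i$.

For two factorizations of $f^n$, we have
\begin{equation}\label{e:order}
N(u,v)\subseteq N(u',v')\iff v=wv'\ \text{ for some branched covering }w.
\end{equation}
Indeed, an inclusion of fields provides a holomorphic $w$. Conversely, $v=wv'$ implies $u'=uw$, so that $w$ is holomorphic. In particular, two factorizations of $f^n$ give the same level if and only if there is a homeomorphism $\mu$ with
\[
u=u'\mu\qquad\text{and}\qquad v'=\mu v.
\]
In this case we call them \emph{equivalent}.

\begin{lemma}\label{l:shift}
There is an order isomorphism $T$ from the subextensions of $K/K_0$ onto the subextensions of $K/K_1$ such that $T(N(u,v))=N(fu,v)$. It takes levels onto levels, and it satisfies $TK_n=K_{n+1}$ and $[TN:K_0]=d\,[N:K_0]$ for every level $N$.
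\end{lemma}

\begin{proof}
The formula is compatible with replacing $v$ by $vf$, and the criterion \eqref{e:order} involves only the right factors. So $T$ is well defined on levels, and $N\subseteq N'$ if and only if $TN\subseteq TN'$. Each $TN$ contains $TK_0=K_1$.

Conversely, let $(u,v)$ be a factorization of $f^{n+1}$ whose level contains $K_1=N(f,f^n)$. By \eqref{e:order} we have $f^n=wv$ for some $w$. Then $u=fw$, so $N(u,v)=T(N(w,v))$.

Every subextension is the directed union of the levels it contains, so $T$ extends to all subextensions by taking unions. The remaining claims follow from the formula.
\end{proof}

\subsection{Recovering $f$ from a large left factor}

The following proposition is the main step.

\begin{proposition}\label{p:large}
If $f$ is not Euclidean, then there exists $C\geq1$ such that every level $N$ of the tower of $f$ with $[N:K_0]>C$ contains $K_1$.
\end{proposition}

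\begin{proof}
By Lemma~\ref{l:euclid} we have $V(K_n)>0$ for all $n$. So every level has positive variance, by Corollary~\ref{c:up}. Let $R$ be the field given by Proposition~\ref{p:smallest}. By part \eqref{i:uniform} of that proposition, it suffices to prove that $K_1\subseteq R$.

By Lemma~\ref{l:shift}, $T^kR$ is the smallest infinite subextension containing $K_k$. The compositum $RK_k$ has the same property, so
\[
T^kR=RK_k\qquad\text{for all }k\geq0.
\]
Suppose that $K_1\not\subseteq R$. Then $R\subsetneq TR$, and applying $T$ repeatedly gives a strictly increasing chain $R\subsetneq TR\subsetneq T^2R\subsetneq\cdots$. Hence
\begin{equation}\label{e:growth}
[RK_k:R]\geq2^k.
\end{equation}

Put $M_j=R\cap K_j$. These levels increase to $R$, so their degrees are unbounded. An order isomorphism preserves intersections, so
\[
M_{j+1}\subseteq TR\cap K_{j+1}=TM_j.
\]
Since $[TM_j:K_0]=d\,[M_j:K_0]$, we conclude that $[M_{j+1}:M_j]\leq d$.

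Now fix $k$, and choose a primitive element of $K_k/K_0$. For all large $j$, its minimal polynomial over $R$ has coefficients in $M_j$. For such $j$ we have $[M_jK_k:M_j]=[RK_k:R]$, so $M_jK_k$ is linearly disjoint from $R$ over $M_j$. Lemma~\ref{l:disjoint}, applied to the tower $K/M_j$, and \eqref{e:growth} give $V(M_j)\leq2^{1-k}$.

As $k$ was arbitrary, $V(M_j)\to0$. Proposition~\ref{p:gap} then gives a level of variance zero, which is a contradiction.
\end{proof}

\begin{corollary}\label{c:finite}
If $f$ is not Euclidean, then there is a finite set $\mathcal N$ of levels such that every level has the form $T^iN$ with $i\geq0$ and $N\in\mathcal N$. In particular, $f^r$ has at most $|\mathcal N|(r+1)$ inequivalent factorizations.
\end{corollary}

\begin{proof}
Take $C$ from Proposition~\ref{p:large}, and let $\mathcal N$ be the set of levels of degree at most $C$. Any other level contains $K_1$, so it is the image under $T$ of a level of smaller degree. By induction, every level has the required form.

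If $N\in\mathcal N$ is ramified over $x\in X_0$, then
\[
1-\omega(x)\geq1-\E\,\xi^x_N\geq1/C.
\]
By Proposition~\ref{p:basic}\eqref{i:RH}, at most $2C$ points satisfy $1-\omega(x)\geq 1/C$. The complement of these points has finitely generated fundamental group, so it has finitely many connected coverings of degree at most $C$, up to isomorphism. Each of the corresponding extensions of $K_0$ has at most $C$ embeddings in $K$ over $K_0$. Hence $\mathcal N$ is finite.

Finally, $T^iN$ contains $K_i$, so it can lie in $K_r$ only if $i\leq r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:factor}]
Choose $k$ so that $K_k$ contains every member of $\mathcal N$. Let $(u,v)$ be a factorization of $f^n$, and write $N(u,v)=T^iN$ with $N\in\mathcal N$. Then $i\leq n$ and $N\subseteq K_{n-i}$. So $N=N(u_0,v_0)$ for some factorization $(u_0,v_0)$ of $f^l$, where $l=\min(k,n-i)$.

The factorizations $(u,v)$ and $(f^iu_0,\,v_0f^{n-i-l})$ of $f^n$ give the same level, so they are equivalent. Absorbing the resulting homeomorphism into $u_0$ and $v_0$ completes the proof.
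\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Branched coverings which commute}\label{s:commuting}

We will apply Corollary~\ref{c:finite} to the composition $h=fg$. The following lemma deals with the case in which $h$ is Euclidean.

\begin{lemma}\label{l:left}
Let $f$ and $h$ be branched coverings of degree at least $2$, and suppose that every iterate of $f$ is a left factor of some iterate of $h$. Then $P_f=P_h$. If $h$ is Euclidean, then so is $f$, and $\nu_f=\nu_h$.
\end{lemma}

\begin{proof}
If $h^n=f^av$, then every local degree of $f^a$ over a point $x$ divides a local degree of $h^n$ over $x$. Hence $\nu_f\leq\nu_h$, and in particular $P_f\subseteq P_h$. If $h$ is Euclidean, then Lemma~\ref{l:euclid} gives
\[
2\leq\sum(1-1/\nu_f)\leq\sum(1-1/\nu_h)=2,
\]
which proves the last claim.

Now let $x\in P_h$, so that $\omega(x)<1$ in the tower of $h$. Put $N=N(f^a,v)$. By Proposition~\ref{p:basic}\eqref{i:RH}, we have $\E\,\xi^x_N\leq\omega(x)+2/\deg f^a$, and this is less than $1$ for large $a$. So $x$ is a critical value of $f^a$, and $x\in P_f$.
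\end{proof}

We will also use the following observation. If $p=\mu p'$, where $p$ and $p'$ are branched coverings commuting with $f$, then $\mu$ commutes with $f$. Indeed,
\begin{equation}\label{e:commute}
\mu fp'=\mu p'f=pf=fp=f\mu p',
\end{equation}
and we can cancel $p'$.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Put $h=fg$. For $0\leq a,b\leq r$ we have the factorization
\[
h^r=(f^{r-a}g^{r-b})\circ(f^ag^b).
\]
In particular, the iterates of $f$ and of $g$ are left factors of iterates of $h$. If $h$ is Euclidean, Lemma~\ref{l:left} gives the first alternative.

Suppose that $h$ is not Euclidean. We have listed $(r+1)^2$ factorizations of $h^r$. For large $r$, two of them are equivalent by Corollary~\ref{c:finite}. Hence
\[
f^ag^b=\mu f^{a'}g^{b'}
\]
for a homeomorphism $\mu$ and some $(a,b)\neq(a',b')$. Comparing degrees, and exchanging the two pairs if necessary, we may assume that $m=a-a'$ and $n=b'-b$ are positive. Cancelling $f^{a'}g^b$ on the right gives $f^m=\mu g^n$. By \eqref{e:commute}, $\mu$ commutes with $f$, and likewise with $g$.
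\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:centralizer}]
Call a factorization of an iterate of $f$ \emph{central} if both factors commute with $f$. Every $g$ commuting with $f$ is the left factor of a central factorization $(g,g')$. If $\deg g=1$, take $g'=g^{-1}$. Otherwise Theorem~\ref{t:main} gives $f^m=\eta g^n$ with $\eta$ commuting with $f$ and $g$, and we take $g'=\eta g^{n-1}$.

Let $\mathcal N$ be as in Corollary~\ref{c:finite}. For each $N\in\mathcal N$, consider the least $i$, if there is one, for which $T^iN$ comes from a central factorization. Choose one such factorization of that level. This produces a finite list $(g_s,g_s')$, $1\leq s\leq q$.

For any central factorization $(g,g')$ there exist $k\geq0$ and $s$ with
\[
N(g,g')=T^kN(g_s,g'_s)=N(f^kg_s,g'_s).
\]
Choose $i,j\geq0$ so that $(g,g'f^i)$ and $(f^kg_s,g_s'f^j)$ are factorizations of the same iterate. They are equivalent, so there is a homeomorphism $\mu$ with $g=f^kg_s\mu$ and $g'_sf^j=\mu g'f^i$. The second equation and \eqref{e:commute} show that $\mu\in\Aut(f)$. Conversely, every map $f^kg_s\mu$ with $\mu\in\Aut(f)$ commutes with $f$.
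\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Thurston maps which commute up to isotopy}\label{s:isotopy}

For a finite set $P\subset S^2$, let $\mathcal B_P$ be the monoid of branched coverings $u$ whose critical values lie in $P$ and which satisfy $u(P)\subseteq P$. Two maps $u,u'\in\mathcal B_P$ are \emph{isotopic rel $P$}, written $u\simeq u'$, if $u'=u\phi$ for a homeomorphism $\phi$ isotopic to the identity rel $P$. Isotopic maps have the same critical values.

We recall the isotopy lifting property \cite[Proposition 11.3]{BM}. If $u\in\mathcal B_P$ and $\phi$ is isotopic to the identity rel $P$, then $\phi u=u\widetilde\phi$ for some $\widetilde\phi$ isotopic to the identity rel $u^{-1}(P)\supseteq P$. It follows that $\simeq$ is compatible with composition on both sides.

Up to isotopy we can no longer cancel on the right. The following lemma is a substitute.

\begin{lemma}\label{l:cancel}
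Suppose $|P|\geq3$, and let $A,B,w,s\in\mathcal B_P$. If $wA\simeq wB$ and $As\simeq Bs$, then $A\simeq B$.
\end{lemma}

\begin{proof}
Replacing $B$ by an isotopic map, we may assume that $wA=wB$. Write $Bs=As\psi$, with $\psi$ isotopic to the identity rel $P$. The map $F=wAs=wBs$ satisfies $F\psi=F$. So $\psi$ is a deck transformation of $F$, and hence a holomorphic automorphism of the Riemann sphere $(S^2,F^*J)$. It fixes at least three points, so it is the identity. Thus $As=Bs$, and $A=B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:isotopy}]
Put $h=fg$. Since $fg\simeq gf$, for $0\leq a,b\leq r$ there is a factorization
\begin{equation}\label{e:isofactor}
h^r=(f^ag^b)\circ v_{a,b},\qquad v_{a,b}\simeq f^{r-a}g^{r-b}.
\end{equation}
By Lemma~\ref{l:left} we have $P_f=P_h=P_g$, and the first alternative holds if $h$ is Euclidean. So assume that $h$ is not Euclidean. Then $|P_h|\geq3$ by Lemma~\ref{l:euclid}. The hypotheses of the theorem remain true when $P$ is replaced by $P_h$, so we assume that $P=P_h$.

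By Corollary~\ref{c:finite}, two of the factorizations \eqref{e:isofactor} are equivalent when $r$ is large. So there is a homeomorphism $\mu$ with
\begin{equation}\label{e:twosided}
f^ag^b=f^{a'}g^{b'}\mu\qquad\text{and}\qquad v_{a',b'}=\mu v_{a,b},
\end{equation}
where, comparing degrees, we may assume that $m=a-a'$ and $n=b'-b$ are positive.

We first check that $\mu(P)=P$. For large $k$, the set of critical values of $h^k$ is $P$. The same is then true of $v_{a,b}h^k\simeq h^kv_{a,b}$, and likewise of $v_{a',b'}h^k$. Since $v_{a',b'}h^k=\mu v_{a,b}h^k$, the claim follows. In particular $\mu\in\mathcal B_P$.

Put $w=f^{a'}g^b$, $t=f^{r-a}g^{r-b'}$ and $s=g^nt$. Then \eqref{e:twosided} gives
\[
wf^m\simeq wg^n\mu\qquad\text{and}\qquad\mu s\simeq f^mt.
\]
The second relation implies $g^n\mu s\simeq g^nf^mt\simeq f^ms$. So $f^m\simeq g^n\mu$ by Lemma~\ref{l:cancel}.

Finally, let $p$ be either $f$ or $g$. Then
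\begin{gather*}
g^n(\mu p)\simeq f^mp\simeq pf^m\simeq pg^n\mu\simeq g^n(p\mu),\\
(\mu p)s\simeq\mu sp\simeq f^mtp\simeq pf^mt\simeq(p\mu)s.
\end{gather*}
Lemma~\ref{l:cancel} gives $\mu p\simeq p\mu$. Thus $\mu$ commutes with $f$ and $g$ up to isotopy, and $f^m\simeq\mu g^n$.
\end{proof}

We finish by showing that the conclusion of Ritt's theorem, as he stated it, fails for branched coverings. The example uses the familiar fact that a suitable power of the twist about a curve with Thurston eigenvalue one commutes with the map up to isotopy (see \cite{Pilgrim}). The map is one of the Latt\`es maps with flaps studied in \cite{BHI}.

We need two results of Bonk and Meyer.
\begin{enumerate}
\item[(a)] Let $f$ be a Thurston map with $|P_f|=4$, and let $\mathcal C\supset P_f$ be a Jordan curve with $f(\mathcal C)\subseteq\mathcal C$. The set $P_f$ divides $\mathcal C$ into four closed arcs. If no component of $S^2\setminus f^{-1}(\mathcal C)$ has closure meeting two opposite arcs, then $f$ is Thurston equivalent to an expanding Thurston map \cite[Theorem 14.2]{BM}.
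\item[(b)] Let $f$ be an expanding Thurston map, and suppose $\phi f=f\phi'$ for homeomorphisms $\phi$ and $\phi'$ which are isotopic rel $P_f$. Then some element of $\Aut(f)$ is isotopic to $\phi$ rel $P_f$ \cite[Theorem 11.1]{BM}.
\end{enumerate}

\begin{example}\label{ex:flap}
View $S^2$ as a square pillow, with seam $\mathcal C$ and set of corners $P$. Divide each face into nine equal squares. Mapping these squares by similarities onto the two faces, in a checkerboard pattern, gives the Latt\`es map of degree $9$ which fixes the corners.

Slit the front face along the top edge of its central square. Into the slit glue a flap, made of two small squares sewn together along three sides, and map these two squares onto the two faces. The result is a Thurston map $f_0$ of degree $10$ with $P_{f_0}=P$. Every corner has a preimage of local degree $2$, and the two ends of the slit have local degree $3$. So $f_0$ is not Euclidean.

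Let $\gamma$ be the horizontal curve around the middle of the pillow, and let $D$ be a Dehn twist about $\gamma$. The preimage $f_0^{-1}(\gamma)$ has four components. Three are isotopic to $\gamma$ rel $P$, and each of these maps with degree $3$. The fourth bounds a disk in the flap, which contains no point of $P$. Hence $D^3f_0=f_0D'$, where $D'$ twists once about each of the first three curves and three times about the fourth. In particular, $D'$ is isotopic to $D^3$ rel $P$.

By (a), after a conjugation, $f_0$ is isotopic rel $P$ to an expanding Thurston map $f$, which is again non-Euclidean. By (b), there exists $\mu\in\Aut(f)$ isotopic to $D^3$ rel $P$. The map $g=f\mu$ commutes with $f$.

Suppose that $f^m\simeq g^n$ for some $m,n\geq1$. Comparing degrees gives $m=n$, so $f^n\mu^n=f^n\phi$ with $\phi$ isotopic to the identity rel $P$. Then $\mu^n\phi^{-1}$ is a deck transformation of $f^n$ with four fixed points, so $\mu^n=\phi$. This is impossible, because $D$ has infinite order in the mapping class group of $(S^2,P)$. Thus $f$ and $g$ have no common iterate, even up to isotopy, and the homeomorphism is needed in both Theorem~\ref{t:main} and Theorem~\ref{t:isotopy}.
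\end{example}

\end{document}
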